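\documentclass[12pt]{article}
\usepackage{amsfonts,amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prob}[thm]{Problem}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Hilb}{\operatorname{Hilb}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\ob}{\operatorname{ob}}
\newcommand{\cO}{\mathcal O}
\newcommand{\PP}{\mathbb P}
\newcommand{\Car}{\mathbf C}
\renewcommand{\labelenumi}{{\rm (\arabic{enumi})}}

\title{Unobstructed curves on a Fano $3$-fold\\
are stable to first order}
\author{Claude}
\date{Autonomous unpublished manuscript}

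\begin{document}
\maketitle

\begin{abstract}
Let $V$ be a smooth Fano $3$-fold in characteristic $0$ with $-K_V$
very ample, and let $C$ be a smooth curve on $V$. We prove that if the
Hilbert scheme of $V$ is nonsingular at $[C]$, then $C$ extends to
every first order deformation of $V$, however large $H^1(N_{C/V})$ may
be. Hence in a family of such $3$-folds over a smooth base, every
generically reduced component of the relative Hilbert scheme of smooth
curves dominates the base. The proof is by reduction modulo $p$. It
also shows that in every characteristic $p$ an unobstructed smooth
curve in $\PP^3$ lifts modulo $p^2$, so that the Hilbert scheme of
smooth space curves is flat over $\mathbb Z$ wherever it is reduced.
Both lifting theorems extend to all coherent sheaves.
\end{abstract}

\section{Introduction}\label{introduction}

Let $V$ be a smooth projective $3$-fold and let $\Hilb^{sc}V$ be the
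Hilbert scheme of smooth connected curves $C$ on $V$. Mumford
\cite{Mumford} discovered a generically non-reduced component of
$\Hilb^{sc}\PP^3$. Mukai and Nasu \cite{MN} and Nasu \cite{N1,N2}
found such components on every del Pezzo $3$-fold and on every prime
Fano $3$-fold. Their method is to place $C$ on a surface $S$ and to
compute the exterior component of the obstruction, that is, its part
normal to $S$. In these papers the $3$-fold is fixed. Here we let it
move, and we compare the obstructions to deforming $C$ inside $V$ with
the obstructions to deforming $C$ together with $V$.

The projection $T_V\to N_{C/V}$ induces a map
\begin{equation}\label{map:kappa}
 \kappa_C: H^1(V,T_V)\longrightarrow H^1(C,N_{C/V}),
\end{equation}
and $C$ extends to the first order deformation of $V$ with class $v$
if and only if $\kappa_C(v)=0$. We call $C$ {\em stable to first
order} if $\kappa_C=0$, and {\em unobstructed} if $\Hilb V$ is
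nonsingular at $[C]$. If $H^1(N_{C/V})=0$, then $C$ has both
properties, and it survives every small deformation of $V$ by
Kodaira's stability theorem \cite{Kodaira}. For curves of large genus
this vanishing often fails, and then the two properties are in general
unrelated. For instance, a line on a general sextic $3$-fold containing
it is a reduced isolated point of the Hilbert scheme, and it is not
stable to first order. We consider the following problem.

\begin{prob}\label{prob}
Suppose that $C$ is unobstructed and $H^1(N_{C/V})\ne0$. For which
$3$-folds $V$ does it follow that $C$ is stable to first order? In
characteristic $p$, does $C$ lift modulo $p^2$ together with $V$?
\end{prob}

Our main result is that on a Fano $3$-fold with very ample
anti-canonical class nothing more has to be assumed about $C$.

\begin{thm}\label{thm:main}
Let $V$ be a smooth projective $3$-fold in characteristic $0$ such
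that $-K_V$ is very ample, and let $C$ be a smooth connected curve on
$V$. If $\Hilb V$ is nonsingular at $[C]$, then $\kappa_C=0$.
\end{thm}

This applies to every del Pezzo $3$-fold of degree at least $2$, to
every smooth quartic $3$-fold, and to every prime Fano $3$-fold of
genus at least $4$. It gives a linear test for singular points of
$\Hilb V$. It also shows that a family of curves which exists only on
special Fano $3$-folds always gives rise to a non-reduced component.

\begin{cor}\label{cor:dominant}
Let $\mathcal V\to B$ be a smooth projective family of $3$-folds as in
Theorem~\ref{thm:main} over a smooth irreducible variety $B$. Then
every irreducible component of $\Hilb^{sc}(\mathcal V/B)$ which does
not dominate $B$ is generically non-reduced.
\end{cor}

Read in the other direction, this is an existence theorem. If the
general member of a generically reduced component of
$\Hilb^{sc}\PP^4$ lies on some smooth cubic or quartic $3$-fold, then
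the general hypersurface of that degree contains a member of the
component (Corollary~\ref{cor:existence}). The ampleness of $-K_V$ in
Theorem~\ref{thm:main} cannot be weakened to ``big and base point
free'' (Example~\ref{ex:weak}).

The projective space has no deformations in equal characteristic, but
it has an arithmetic one. We refer to \cite[\S3]{EH} for the problem
of lifting space curves to characteristic $0$.

\begin{thm}\label{thm:space}
\begin{enumerate}
\item Let $k$ be an algebraically closed field of characteristic $p>0$
and let $C\subset\PP^3_k$ be a smooth connected curve. If
$\Hilb\PP^3_k$ is nonsingular at $[C]$, then $C$ lifts to
$\PP^3_{W_2(k)}$.
\item Every generically reduced component of
$\Hilb^{sc}\PP^3_{\mathbb Z}$ dominates $\Spec\mathbb Z$. Hence this
scheme is flat over $\mathbb Z$ at every point where it is reduced.
\end{enumerate}
\end{thm}

Thus a smooth space curve which does not lift to characteristic $0$
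lies only on non-reduced components of the Hilbert scheme over
$\mathbb Z$. By Vakil's theorem \cite{Vakil}, both statements fail for
curves in projective spaces of large dimension (cf.~\S\ref{murphy}).

The main tool is a construction in characteristic $p$. Every
homomorphism $\sigma:F_*\cO_V\to\cO_V$ defines a square-zero extension
$V_\sigma$ of $V$ by means of Witt vectors. If $\sigma(1)=1$, this is
the canonical lifting modulo $p^2$ of Zdanowicz \cite{Z} and
Achinger--Zdanowicz \cite{AZ}. If $\sigma(1)=0$, it is a first order
deformation, and for a Fano $3$-fold in large characteristic every
first order deformation arises in this way (\S\ref{preliminaries}).
Surfaces in $V$ lift canonically to $V_\sigma$, through the
Teichm\"uller representatives of their equations (cf.~\cite{AZ}).
We therefore want enough surfaces through $C$ for the exterior
components to detect the whole obstruction.

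These surfaces are produced by $C$ itself. Let $\Sigma$ be an
anti-canonical divisor. The dual of $H^1(N_{C/V})$ is the space of
first order deformations of $C$ which fix the points of $C\cap\Sigma$;
the same duality underlies the Lagrangian subvarieties of \cite{IMan}.
If $C$ is unobstructed, such a deformation extends to order $p-1$,
still fixing these points, and sweeps out an infinitesimal surface.
This surface is smooth only at the general point of $C$. The heart of
the paper is a residue formula showing that its Teichm\"uller lifting
nevertheless contributes no poles (\S\ref{boundary}). The two theorems
are deduced in \S\ref{obstruction}, where they are also extended to
coherent sheaves. Applications and examples are given in
\S\ref{example}.

\paragraph{Notation and Conventions}
The ground field $k$ is algebraically closed. Unless otherwise stated,
$V$ is a smooth projective $3$-fold over $k$, $C\subset V$ is a smooth
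connected curve with ideal sheaf $\mathcal I_C$, and $N=N_{C/V}$.
We write $K$ for the canonical bundle of $V$, and $W_2$ for the Witt
vectors of length two. Deformations and liftings are flat. The
coefficient of a monomial $m$ in a power series $f$ is denoted by
$[m]f$. In \S\ref{preliminaries} and \S\ref{boundary} the
characteristic of $k$ is $p>0$, and $F$ is the absolute Frobenius
morphism of $V$.

\section{Preliminaries}\label{preliminaries}

\subsection{The Cartier operator}\label{cartier}

We refer to \cite[\S1.3]{BK} for the following facts. Let
$B^i\subset Z^i\subset F_*\Omega^i_V$ be the $\cO_V$-modules of exact
and of closed $i$-forms. There are exact sequences
\begin{gather}
 0\longrightarrow Z^i\longrightarrow F_*\Omega_V^i
 \overset{d}\longrightarrow B^{i+1}\longrightarrow0,\label{ses:d}\\
 0\longrightarrow B^i\longrightarrow Z^i
 \overset{\Car}\longrightarrow\Omega_V^i\longrightarrow0,\label{ses:C}
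\end{gather}
where $\Car$ is the Cartier operator. It satisfies
$\Car(a^p\omega)=a\Car(\omega)$ and $\Car(a^{p-1}da)=da$. On $3$-forms
it is computed term by term in formal coordinates: for $c\in k$,
\begin{equation}\label{eq:cartier}
 \Car\Bigl(c\,x^iy^jz^l\,\frac{dx\,dy\,dz}{xyz}\Bigr)
 =c^{1/p}x^{i/p}y^{j/p}z^{l/p}\,\frac{dx\,dy\,dz}{xyz}
\end{equation}
if $p$ divides $i$, $j$ and $l$, and the left hand side is $0$
otherwise. The Cartier operator on $1$-forms in one variable is given
by the same rule and denoted by the same symbol.

An element of $\Hom(F_*\cO_V,\cO_V)$ is an additive map
$\sigma:\cO_V\to\cO_V$ with $\sigma(a^pb)=a\sigma(b)$. A section
$\varphi$ of $K^{1-p}$ defines such a map by
$a\mapsto\Car(a\varphi\omega^p)/\omega$, where $\omega$ is a local
generator of $K$. This gives an additive bijection
$$
 H^0(V,K^{1-p})\simeq\Hom(F_*\cO_V,\cO_V).
$$
For a nonzero $s\in H^0(K^{-1})$, let $\Omega_s$ be the rational
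$3$-form $1/s$, and let $\sigma_s$ be the map corresponding to
$s^{p-1}$. It is characterized by
\begin{equation}\label{eq:sigma}
 \sigma_s(a)\,\Omega_s=\Car(a\,\Omega_s).
\end{equation}

\begin{lem}\label{lem:span}
Assume that $\Sym^{p-1}H^0(K^{-1})\to H^0(K^{1-p})$ is surjective. Let
$U$ be a non-empty open subset of $H^0(K^{-1})\setminus\{0\}$ stable
under $k^\times$. Then every $\sigma\in\Hom(F_*\cO_V,\cO_V)$ is a
finite sum of maps $\sigma_s$ with $s\in U$.
\end{lem}
\begin{proof}
A linear form on $\Sym^{p-1}H^0(K^{-1})$ which kills $s^{p-1}$ for all
$s\in U$ does so for all $s$. It is then zero, because $(p-1)!$ is
invertible in $k$. Hence the sections $s^{p-1}$ ($s\in U$) span
$H^0(K^{1-p})$. Nonzero coefficients can be absorbed into $s$ by
extracting roots.
\end{proof}

\subsection{Extensions defined by Witt vectors}\label{witt}

Put
$$
 P(X,Y):=\frac{X^p+Y^p-(X+Y)^p}{p}\in\mathbb Z[X,Y].
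$$
The sheaf $W_2\cO_V$ is a square-zero extension of $\cO_V$ by
$F_*\cO_V$. For $\sigma\in\Hom(F_*\cO_V,\cO_V)$, let $\cO_\sigma$ be
its push-out along $\sigma$. Explicitly, $\cO_\sigma=\cO_V\times\cO_V$
with the ring operations
\begin{equation}\label{eq:ring}
\begin{aligned}
 (a,b)+(a',b')&=\bigl(a+a',\ b+b'+\sigma P(a,a')\bigr),\\
 (a,b)\,(a',b')&=(aa',\ ab'+a'b).
\end{aligned}
\end{equation}
Let $V_\sigma$ be the scheme with this structure sheaf. We have
$p=(0,\sigma(1))$ in $\cO_\sigma$. If $\sigma(1)=1$, then $V_\sigma$ is
a lifting of $V$ over $W_2(k)$ (cf.~\cite{Z,AZ}). If $\sigma(1)=0$,
then $\sigma$ kills $k$, and $V_\sigma$ is a deformation of $V$ over
$k[\varepsilon]/(\varepsilon^2)$, where $c\in k$ acts as $(c,0)$ and
$\varepsilon$ as $(0,1)$.

\begin{prop}\label{prop:all}
Assume that
$$
 H^0(K^{p+1})=H^0(\Omega_V^2\otimes K)=H^1(\Omega_V^2\otimes K^p)
 =H^2(\Omega_V^1\otimes K^p)=0.
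$$
Then every first order deformation of $V$ is isomorphic to $V_\sigma$
for some $\sigma$ with $\sigma(1)=0$.
\end{prop}
\begin{proof}
First order deformations of $V$ correspond to extensions
$0\to\cO_V\to\mathcal E\to\Omega^1_V\to0$. The structure sheaf of the
deformation consists of the pairs $(a,e)\in\cO_V\oplus\mathcal E$ such
that $e$ maps to $da$, with product $(a,e)(a',e')=(aa',ae'+a'e)$.

Suppose that $\mathcal E$ is the push-out of \eqref{ses:C}, for $i=1$,
along some $\tau:B^1\to\cO_V$. Thus $\mathcal E$ is the quotient of
$Z^1\oplus\cO_V$ by the pairs $(\beta,-\tau\beta)$, $\beta\in B^1$. Put
$\sigma=\tau\circ d$, and send $(a,b)\in\cO_\sigma$ to $(a,e)$, where
$e$ is the class of $(a^{p-1}da,\,b)$. The identities
\begin{align*}
 (a+a')^{p-1}d(a+a')+dP(a,a')&=a^{p-1}da+{a'}^{p-1}da',\\
 (aa')^{p-1}d(aa')&=a^p\cdot{a'}^{p-1}da'+{a'}^p\cdot a^{p-1}da
\end{align*}
show that this is an isomorphism of deformations.

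It remains to show that $\Hom(B^1,\cO_V)\to\Ext^1(\Omega^1_V,\cO_V)$
is surjective. For this it is enough that $\Ext^1(Z^1,\cO_V)=0$, or by
Serre duality that $H^2(Z^1\otimes K)=0$. Tensoring \eqref{ses:d} and
\eqref{ses:C} with $K$, we get exact sequences
\begin{gather*}
 H^0(B^3\otimes K)\longrightarrow H^1(Z^2\otimes K)
   \longrightarrow H^1(\Omega_V^2\otimes K^p),\\
 H^0(\Omega_V^2\otimes K)\longrightarrow H^1(B^2\otimes K)
   \longrightarrow H^1(Z^2\otimes K),\\
 H^1(B^2\otimes K)\longrightarrow H^2(Z^1\otimes K)
   \longrightarrow H^2(\Omega_V^1\otimes K^p).
\end{gather*}
Since $H^0(B^3\otimes K)\subset H^0(K^{p+1})=0$, the three middle
terms vanish in turn.
\end{proof}

\subsection{Liftings of curves and obstructions}\label{liftings}

Let $A$ be a ring of characteristic $p$, and let $\sigma:A\to A$ be an
additive map with $\sigma(a^pb)=a\sigma(b)$. Define the ring
$A_\sigma=A\times A$ by \eqref{eq:ring}. Let $I\subset A$ be generated
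by a regular sequence $y,z$. By a {\em lifting} of $I$ we mean an
ideal $\tilde I\subset A_\sigma$ which maps onto $I$ and satisfies
$\tilde I\cap(0\times A)=0\times I$. Liftings are exactly the subsets
$$
 \tilde I=\{(G,b)\mid G\in I,\ b\bmod I=\delta(G)\},
$$
where $\delta:I\to A/I$ is a map such that
\begin{equation}\label{eq:delta}
 \delta(aG)=a\,\delta(G),\qquad
 \delta(G+G')=\delta(G)+\delta(G')+\sigma P(G,G')
\end{equation}
for $a\in A$ and $G,G'\in I$. We identify $\tilde I$ with $\delta$.

\begin{lem}\label{lem:delta}
\begin{enumerate}
\item There is a lifting $\delta_0$ given by
$\delta_0(ay+bz)=\sigma P(ay,bz)\bmod I$.
\item Every lifting $\delta$ satisfies $\delta(G+G')=\delta(G)$ for
$G\in I$ and $G'\in I^p$.
\end{enumerate}
\end{lem}
\begin{proof}
Since $I^{2p-1}\subset(y^p,z^p)$, we have $\sigma(I^{2p-1})\subset I$.
The polynomial $P(X,Y)$ is a combination of the monomials
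$X^{p-i}Y^i$ with $1\le i\le p-1$. Hence $\sigma P(G,G')\in I$ if
$G,G'\in I^2$, and also if $G\in I$ and $G'\in I^p$.

(1) The ideal generated by $(y,0)$ and $(z,0)$ consists of the pairs
$(ay+bz,\ \sigma P(ay,bz)+c)$ with $a,b\in A$ and $c\in I$. If
$ay+bz=0$, then $a,b\in I$, and the second entry lies in $I$. So this
ideal is a lifting.

(2) By \eqref{eq:delta}, $\delta$ kills a product of two elements of
$I$, and it is additive on $I^2$. So it kills $I^2\supset I^p$. The
second formula of \eqref{eq:delta} now gives the assertion.
\end{proof}

We return to $C\subset V$ and $\sigma\in\Hom(F_*\cO_V,\cO_V)$.
Liftings of $\mathcal I_C$ exist locally by Lemma~\ref{lem:delta}~(1).
By \eqref{eq:delta} they form a torsor $\mathcal L_\sigma$ under
$N=\mathcal Hom(\mathcal I_C,\cO_C)$.

\begin{dfn}
We denote the class of $\mathcal L_\sigma$ by
$\ob_\sigma(C)\in H^1(C,N)$.
\end{dfn}

If $\sigma(1)$ is $0$ or $1$, the condition
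$\tilde I\cap(0\times A)=0\times I$ is the local criterion of flatness
over $k[\varepsilon]/(\varepsilon^2)$ or $W_2(k)$. In these cases
$\ob_\sigma(C)=0$ if and only if $C$ extends to a flat closed
subscheme of $V_\sigma$. The sum of a solution of \eqref{eq:delta} for
$\sigma$ and a solution for $\sigma'$ is a solution for
$\sigma+\sigma'$. Therefore
\begin{equation}\label{eq:additive}
 \ob_{\sigma+\sigma'}(C)=\ob_\sigma(C)+\ob_{\sigma'}(C).
\end{equation}

\section{Deformations with a fixed boundary}\label{boundary}

Let $s$ be a nonzero section of $K^{-1}$ and let $\Sigma$ be its
divisor. Throughout this section we assume that $\Sigma$ is
{\em transversal} to $C$, that is, the scheme $C\cap\Sigma$ is finite
and reduced (possibly empty). No positivity of $-K_V$ is needed. We
prove the following.

\begin{thm}\label{thm:key}
If $\Hilb V$ is nonsingular at $[C]$, then $\ob_{\sigma_s}(C)=0$.
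\end{thm}

The form $\Omega_s$ generates $K(\Sigma)$. By adjunction, contraction
with $\Omega_s$ is a perfect pairing $N(-\Sigma)\times N\to K_C$. For
$\alpha\in H^0(N(-\Sigma))$ we write
$$
 \lambda_\alpha:N\longrightarrow K_C,\qquad
 \nu\longmapsto\Omega_s(\alpha,\nu,\,\cdot\,).
$$
By Serre duality we obtain a perfect pairing
\begin{equation}\label{eq:duality}
 H^0(N(-\Sigma))\times H^1(N)\longrightarrow H^1(K_C)\simeq k,
 \qquad(\alpha,o)\longmapsto\lambda_\alpha(o).
\end{equation}

Put $T=\Spec k[t]/(t^p)$. We say that a deformation
$\mathcal C\subset V\times T$ of $C$ has a {\em fixed boundary} if
$\mathcal C\cap(\Sigma\times T)=(C\cap\Sigma)\times T$. Its first
order part is then a section of $N(-\Sigma)$. The nonsingularity of
$\Hilb V$ is used only in the next lemma.

\begin{lem}\label{lem:flow}
If $\Hilb V$ is nonsingular at $[C]$, then every
$\alpha\in H^0(N(-\Sigma))$ is the first order part of a deformation
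over $T$ with a fixed boundary.
\end{lem}
\begin{proof}
Let $U$ be a nonsingular connected affine neighborhood of $[C]$ whose
closed points $u$ correspond to smooth curves $C_u$ transversal to
$\Sigma$. Let $N_u$ be the normal bundle of $C_u$. Both
$h^0(N_u)=\dim U$ and $\chi(N_u)$ are constant. Hence so is
$h^0(N_u(-\Sigma))=h^1(N_u)$. By Grauert's theorem the spaces
$H^0(N_u(-\Sigma))$ form a subbundle of the tangent bundle of $U$. Let
$D$ be a section of this subbundle with value $\alpha$ at $[C]$.

Intersection with $\Sigma$ defines a morphism $r:U\to\Hilb\Sigma$. Its
differential at $u$ is the restriction
$H^0(N_u)\to H^0(N_u|_{C_u\cap\Sigma})$, which kills $D(u)$. Since $U$
is reduced, the derivation $D$ kills every function pulled back by
$r$. By the Leibniz rule,
$$
 \cO_{U,[C]}\longrightarrow k[t]/(t^p),\qquad
 f\longmapsto\sum_{i=0}^{p-1}\frac{(D^if)([C])}{i!}\,t^i
$$
is a homomorphism of $k$-algebras. The corresponding morphism $T\to U$
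has tangent vector $\alpha$, and its composite with $r$ is constant.
\end{proof}

\begin{prop}\label{prop:core}
Let $\mathcal C$ be a deformation of $C$ over $T$ with a fixed
boundary, and let $\alpha$ be its first order part. Then
$\lambda_\alpha(\ob_{\sigma_s}(C))=0$ in $H^1(K_C)$.
\end{prop}
\begin{proof}
Put $\sigma=\sigma_s$. We may assume that $\alpha\ne0$. We shall
construct a map of sheaves $\theta:\mathcal L_\sigma\to K_C$ such that
\begin{equation}\label{eq:equivariant}
 \theta(\delta+\nu)=\theta(\delta)+\lambda_\alpha(\nu)
 \qquad(\delta\in\mathcal L_\sigma,\ \nu\in N).
\end{equation}
This suffices. Indeed, if $\delta_i$ are liftings on the members of an
open cover, then $\lambda_\alpha(\ob_\sigma(C))$ is represented by
$\lambda_\alpha(\delta_j-\delta_i)=\theta(\delta_j)-\theta(\delta_i)$,
which is a coboundary.

\medskip\noindent
{\bf Step 1.} We define $\theta(\delta)$ as a rational $1$-form.

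Let $\eta$ be the generic point of $C$, and let $I$ be the maximal
ideal of the two-dimensional regular local ring $\cO_{V,\eta}$. The
homomorphism
$$
 \cO_{V,\eta}\longrightarrow\cO_{\mathcal C,\eta}\simeq k(C)[t]/(t^p)
$$
is an isomorphism on residue fields. Since $\alpha\ne0$, some element
of $I$ maps to a generator of $(t)$. So the homomorphism is
surjective, and its kernel contains an element $G\notin I^2$. As
$\cO_{V,\eta}/(G)$ is a discrete valuation ring, the kernel equals
$(G)+I^p$. One should think of $G$ as an equation of the surface swept
out by $\mathcal C$. It is unique up to replacing it by $uG+G'$, where
$u$ is a unit and $G'\in I^p$.

The linear form $\nu\mapsto\nu(G)$ on the two-dimensional space
$N_\eta$ is nonzero and kills $\alpha$. Since $\lambda_\alpha$ also
kills $\alpha$, there is a unique rational $1$-form $\omega_G$ on $C$
with $\lambda_\alpha(\nu)=\nu(G)\,\omega_G$. We put
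$$
 \theta(\delta):=\delta(G)\,\omega_G.
$$
Then \eqref{eq:equivariant} holds. If $G$ is replaced by $uG+G'$, then
$\omega_G$ is divided by $u|_C$, while $\delta(G)$ is multiplied by
$u|_C$ by Lemma~\ref{lem:delta}~(2). Hence $\theta$ does not depend on
$G$.

\medskip\noindent
{\bf Step 2.} We compute $\theta$ near a closed point $q\in C$.

Choose regular parameters $x,y,z$ of $\cO_{V,q}$ with
$\mathcal I_{C,q}=(y,z)$. If $q\in\Sigma$, we take for $x$ a local
equation of $\Sigma$, which is possible by transversality. Let
$\delta_0$ be the lifting of Lemma~\ref{lem:delta}~(1) near $q$.
Formally at $q$, the deformation $\mathcal C$ has equations
$$
 y=Y:=\sum_{i=1}^{p-1}Y_it^i,\qquad z=Z:=\sum_{i=1}^{p-1}Z_it^i,
 \qquad Y_i,Z_i\in k[[x]].
$$
Here $Y_1=\alpha(y)$ and $Z_1=\alpha(z)$. Exchanging $y$ and $z$ if
necessary, we assume that $Y_1\ne0$.

We work in the ring $A=k((x))[[y,z]]$, which contains $\cO_{V,\eta}$.
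The map $\sigma$ extends to $A$ by \eqref{eq:cartier} and
\eqref{eq:sigma}, and $\delta_0$ extends by its defining formula.
Since $Y_1$ is invertible in $k((x))$, there is a polynomial
$g(y)\in y\,k((x))[y]$ with $g(Y)\equiv Z\bmod t^p$. The kernel of the
substitution $A\to k((x))[t]/(t^p)$, $(y,z)\mapsto(Y,Z)$, is
$(z-g)+(y,z)^p$. This kernel contains $G$. By the last paragraph of
Step~1, applied in $A$, we may therefore compute $\theta(\delta_0)$
with $z-g$ in place of $G$.

Write
$$
 \Omega_s=h\,dy\wedge dz\wedge dx,\qquad
 h=\sum_{i\ge0}h_i(x,y)\,z^i,\qquad\bar h=h(x,0,0).
$$
Then $\lambda_\alpha(\nu)=\bar h\,(Y_1\nu(z)-Z_1\nu(y))\,dx$. The
linear term of $g$ is $(Z_1/Y_1)y$, so
$\omega_{z-g}=\bar h\,Y_1\,dx$. By \eqref{eq:cartier} and
\eqref{eq:sigma}, every $a\in A$ satisfies
$$
 \sigma(a)|_{y=z=0}\ \bar h\,dx
 =\Car\bigl([y^{p-1}z^{p-1}](ah)\,dx\bigr).
$$
Since $\delta_0(z-g)=\sigma P(z,-g)|_{y=z=0}$, it follows that
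\begin{equation}\label{eq:theta1}
 \theta(\delta_0)=
 \Car\Bigl(Y_1^p\,[y^{p-1}z^{p-1}]\bigl(P(z,-g)\,h\bigr)\,dx\Bigr).
\end{equation}
From $\frac1p\binom pi\equiv(-1)^{i-1}/i\bmod p$ we get
$P(z,-g)=\sum_{i=1}^{p-1}z^{p-i}g^i/i$. Hence
$$
 [z^{p-1}]\bigl(P(z,-g)\,h\bigr)=H(x,y,g),\qquad\text{where}\quad
 H(x,y,z):=\sum_{i=1}^{p-1}h_{i-1}(x,y)\,\frac{z^i}{i}.
$$
Now we use the invariance of the residue under the change of parameter
$y=Y(t)$ over the field $k((x))$. In characteristic $p$ we have
$Y^p=Y_1^pt^p(1+O(t^p))$. Therefore
\begin{align*}
 Y_1^p\,[y^{p-1}]H(x,y,g)
 &=Y_1^p\,\Res_{t=0}\frac{H(x,Y,g(Y))}{Y^p}\,
   \frac{\partial Y}{\partial t}\,dt\\
 &=[t^{p-1}]\Bigl(H(x,Y,Z)\,\frac{\partial Y}{\partial t}\Bigr).
\end{align*}
Substituting this into \eqref{eq:theta1}, we obtain
\begin{equation}\label{eq:theta2}
 \theta(\delta_0)=\Car\Bigl([t^{p-1}]\Bigl(H(x,Y,Z)\,
 \frac{\partial Y}{\partial t}\Bigr)\,dx\Bigr).
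\end{equation}
The polynomial $g$, whose coefficients may have poles at $x=0$, no
longer appears.

\medskip\noindent
{\bf Step 3.} We show that $\theta$ takes values in $K_C$.

By \eqref{eq:equivariant} it is enough to show that $\theta(\delta_0)$
is regular at $q$. If $q\notin\Sigma$, then $h$ and $H$ lie in
$k[[x,y,z]]$. If $q\in\Sigma$, then $xh$ and $xH$ lie in $k[[x,y,z]]$,
and $x$ divides every $Y_i$ because the boundary is fixed. In both
cases the coefficient of $t^{p-1}$ in \eqref{eq:theta2} lies in
$k[[x]]$. Since $\Car$ preserves $k[[x]]\,dx$, the form
$\theta(\delta_0)$ is regular at $q$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:key}]
By Lemma~\ref{lem:flow} and Proposition~\ref{prop:core}, the class
$\ob_{\sigma_s}(C)$ is orthogonal to all of $H^0(N(-\Sigma))$ under
the perfect pairing \eqref{eq:duality}.
\end{proof}

The expression in \eqref{eq:theta2} is a truncated primitive of
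$\Omega_s$ pulled back to $\mathcal C$. It resembles the integrand of
the potential function for curves on a $3$-fold with trivial canonical
class (cf.~\cite{Clemens}). For such $3$-folds
Theorem~\ref{thm:key} reads as follows.

\begin{ex}
Suppose that $K$ is trivial and $V$ is Frobenius split; for example,
$V$ is an ordinary abelian $3$-fold. Then $\Sigma=\emptyset$, and $s$
can be scaled so that $\sigma_s(1)=1$. Hence every unobstructed smooth
curve on $V$ lifts to the canonical lifting $V_{\sigma_s}$ of $V$
modulo $p^2$.
\end{ex}

\section{Deforming curves together with the $3$-fold}
\label{obstruction}

\subsection{Space curves}

\begin{proof}[Proof of Theorem~\ref{thm:space}]
(1) Choose coordinates on $\PP^3$ such that the union $\Sigma$ of the
four coordinate planes is transversal to $C$. Let $s$ be the section
of $K^{-1}$ with $\Omega_s=dx\,dy\,dz/xyz$ in affine coordinates. Its
divisor is $\Sigma$, and $\sigma_s(1)=1$ by \eqref{eq:cartier}. Thus
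$V_{\sigma_s}$ is a lifting of $V=\PP^3_k$ over $W_2(k)$. Since
$H^1(T_{\PP^3})=0$, this lifting is isomorphic to $\PP^3_{W_2(k)}$.
By Theorem~\ref{thm:key}, $C$ lifts to it.

(2) Suppose that a generically reduced component lies over a prime
$p$. It contains a non-empty open subscheme $U$ of
$\Hilb^{sc}\PP^3_{\mathbb Z}$ which is integral, so that $p=0$ on $U$.
After shrinking $U$, we may assume that it is smooth over
$\mathbb F_p$. By (1), a point of $U$ with values in
$k=\overline{\mathbb F}_p$ extends to a morphism $\Spec W_2(k)\to U$.
This is impossible, because $p\ne0$ in $W_2(k)$.

Consequently no prime number lies in a minimal prime ideal of a
reduced local ring of $\Hilb^{sc}\PP^3_{\mathbb Z}$. Such a ring is
torsion free, hence flat, over $\mathbb Z$.
\end{proof}

\subsection{Curves on a Fano $3$-fold}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Choose a finitely generated subring $R\subset k$ and a model
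$C_R\subset V_R$ of $C\subset V$. We take both schemes to be smooth
and projective over $R$ with geometrically connected fibers, and the
relative anti-canonical bundle to be very ample. After inverting an
element of $R$, the modules $H^1(T_{V_R/R})$ and $H^1(N_{C_R/V_R})$
are free and commute with base change, and every geometric fiber
$C'\subset V'$, with $K'=K_{V'}$, has the following properties:
\begin{itemize}
\item[(a)] $\Hilb V'$ is nonsingular at $[C']$;
\item[(b)] $H^0(\Omega^2_{V'}\otimes K')=0$.
\end{itemize}
For (a), the smooth locus of $\Hilb(V_R/R)\to\Spec R$ is open, and it
contains the generic point of the section $[C_R]$. Property (b) holds
for $V$ by the Akizuki--Nakano vanishing theorem, and it spreads out
by semicontinuity. By Serre's vanishing theorem over $R$ and Serre
duality, there is an integer $m_0$ such that for all $m\ge m_0$ and
all geometric fibers:
\begin{itemize}
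\item[(c)] $H^1(\Omega^2_{V'}\otimes{K'}^m)
 =H^2(\Omega^1_{V'}\otimes{K'}^m)=0$;
\item[(d)] $\Sym^mH^0({K'}^{-1})\to H^0({K'}^{-m})$ is surjective.
\end{itemize}
Finally we invert $m_0!$ in $R$.

Let $C'\subset V'$ be the geometric fiber over a closed point of
$\Spec R$. Its characteristic $p$ exceeds $m_0$. By Bertini's theorem,
the sections $s\in H^0({K'}^{-1})$ whose divisor is transversal to
$C'$ form a non-empty open set. For these sections
$\ob_{\sigma_s}(C')=0$, by (a) and Theorem~\ref{thm:key}. By (d),
Lemma~\ref{lem:span} and \eqref{eq:additive}, it follows that
$$
 \ob_\sigma(C')=0\qquad
 \text{for every }\sigma\in\Hom(F_*\cO_{V'},\cO_{V'}).
$$
By (b), (c) and the ampleness of ${K'}^{-1}$,
Proposition~\ref{prop:all} applies to $V'$. Hence $C'$ extends to
every first order deformation of $V'$, that is, $\kappa_{C'}=0$.

Thus the entries of the matrix of
$H^1(T_{V_R/R})\to H^1(N_{C_R/V_R})$ lie in every maximal ideal of
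$R$. As $R$ is a finitely generated domain over $\mathbb Z$, they are
zero. Therefore $\kappa_C=0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:dominant}]
Let $W$ be a generically reduced component, and let $B'\subset B$ be
the closure of its image, with the reduced structure. By generic
smoothness, $W$ contains a non-empty open subscheme $W^\circ$ of
$\Hilb^{sc}(\mathcal V/B)$ which is smooth over the nonsingular locus
of $B'$. Take a curve $C\subset\mathcal V_b$ belonging to $W^\circ$.
The fiber of $W^\circ$ over $b$ is open in $\Hilb\mathcal V_b$, so $C$
is unobstructed. By Theorem~\ref{thm:main}, every tangent vector to
$B$ at $b$ lifts to a tangent vector to $W^\circ$ at $[C]$. Hence
$T_bB'=T_bB$, and so $B'=B$.
\end{proof}

\subsection{Coherent sheaves}\label{sheaves}

We call a coherent sheaf on $V$ {\em unobstructed} if its deformation
functor on Artinian local $k$-algebras, with $V$ fixed, is smooth.
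For example, $\mathcal F$ is unobstructed if
$\Ext^1(\mathcal F,\mathcal F)=0$, whatever
$\Ext^2(\mathcal F,\mathcal F)$ may be.

\begin{thm}\label{thm:sheaves}
Let $V$ be as in Theorem~\ref{thm:main} and let $\tilde V$ be a first
order deformation of $V$; or let $V=\PP^3_k$ in characteristic $p$ and
$\tilde V=\PP^3_{W_2(k)}$. Then every unobstructed coherent sheaf
$\mathcal F$ on $V$ lifts to $\tilde V$.
\end{thm}
\begin{proof}
We reduce to curves by taking syzygies and a degeneracy locus. In this
proof $\cO(n)$ stands for $K^{-n}$. We have
$H^1(\cO_V)=H^2(\cO_V)=0$. So line bundles extend uniquely to every
infinitesimal deformation of $V$, and $H^2(\cO(-1))=0$.

For $n\gg0$ take an exact sequence
$$
 0\longrightarrow\mathcal G\longrightarrow\cO(-n)^{\oplus a}
 \longrightarrow\mathcal F\longrightarrow0
$$
with $H^1(\mathcal F(n))=H^1(\mathcal F(n-1))=0$. Then
$\Ext^1(\mathcal G,\cO(-n))\simeq H^2(\mathcal G(n-1))^\vee=0$. Hence
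the first map extends to every infinitesimal deformation of
$\mathcal G$, whether or not $V$ is deformed at the same time. The
cokernel of the extended map is a deformation of $\mathcal F$. Since
$H^1(\mathcal F(n))=0$, the second map extends to every lifting of this
cokernel over a small extension, and its kernel lifts the given
deformation of $\mathcal G$. It follows that $\mathcal G$ is
unobstructed, and that $\mathcal F$ lifts to $\tilde V$ if
$\mathcal G$ does. After three such steps, with $a$ large, we may
assume that $\mathcal F$ is locally free of rank $r\ge2$.

For $n\gg0$, a general map $\cO(-n)^{\oplus(r-1)}\to\mathcal F$
degenerates along a smooth curve $C$, possibly empty or disconnected.
This is Kleiman's Bertini theorem \cite{Kleiman}, which holds in every
characteristic once $\mathcal F(n-1)$ is globally generated. We obtain
an exact sequence
$$
 0\longrightarrow\cO(-n)^{\oplus(r-1)}\longrightarrow\mathcal F
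 \longrightarrow\mathcal I_C\otimes L\longrightarrow0
$$
with a line bundle $L$. We may again assume that
$H^1(\mathcal F(n))=H^1(\mathcal F(n-1))=0$. Then
$$
 \Ext^2(\mathcal I_C\otimes L,\cO(-n))\simeq
 H^1(\mathcal I_C\otimes L(n-1))^\vee=0.
$$
So the extension class extends to every infinitesimal deformation of
$C$, and gives a deformation of $\mathcal F$. Since
$H^1(\mathcal F(n))=0$, the first map extends to every lifting of the
latter over a small extension. By the Hilbert--Burch theorem, the
maximal minors of the extended map define a lifting of the given
deformation of $C$. Hence $C$ is unobstructed, and so is each of its
connected components. By Theorem~\ref{thm:main} or
Theorem~\ref{thm:space}, $C$ lifts to $\tilde V$. The extension class
lifts with it, and therefore $\mathcal F$ lifts to $\tilde V$.
\end{proof}

\section{Applications and examples}\label{example}

In \S\ref{hypersurface} and \S\ref{sharp} the characteristic is $0$.

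\subsection{Curves on cubic and quartic $3$-folds}\label{hypersurface}

The vanishing of $H^1(N)$ is the standard sufficient condition for a
curve to be unobstructed. For a large class of curves it is also
necessary, on every smooth cubic or quartic $3$-fold.

\begin{cor}\label{cor:converse}
Let $V\subset\PP^4$ be a smooth hypersurface of degree $n\le4$. Let
$C\subset V$ satisfy $H^1(N_{C/\PP^4})=0$ and
$H^1(\PP^4,\mathcal I_{C/\PP^4}(n))=0$. Then:
\begin{enumerate}
\item $\Hilb V$ is nonsingular at $[C]$ if and only if
$H^1(N_{C/V})=0$.
\item Every component of $\Hilb^{sc}V$ through $[C]$ of dimension
greater than $(5-n)\deg C$ is generically non-reduced.
\end{enumerate}
\end{cor}
\begin{proof}
Consider the sequence $0\to N_{C/V}\to N_{C/\PP^4}\to\cO_C(n)\to0$. By
the two assumptions, the composite
$H^0(\cO_V(n))\to H^0(\cO_C(n))\to H^1(N_{C/V})$ is surjective. It is
also the composite of $H^0(\cO_V(n))\to H^1(T_V)$ with $\kappa_C$.
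Hence $\kappa_C$ is surjective, and (1) follows from
Theorem~\ref{thm:main}. The assumptions are open conditions, and
$\chi(N_{C/V})=(5-n)\deg C$. So (2) follows by applying (1) to a
general member of the component.
\end{proof}

\begin{cor}\label{cor:existence}
Let $W$ be a generically reduced component of $\Hilb^{sc}\PP^4$ whose
general member lies on a smooth hypersurface of degree $n\le4$. Then a
general hypersurface of degree $n$ contains a member of $W$.
\end{cor}
\begin{proof}
Let $W^\circ\subset W$ be a non-empty nonsingular open subscheme of
$\Hilb^{sc}\PP^4$ on which $h^0(\cO_C(n))$ and
$h^0(\mathcal I_{C/\PP^4}(n))$ are constant. The restriction maps
$H^0(\cO_{\PP^4}(n))\to H^0(\cO_C(n))$ form a map of vector bundles of
constant rank on $W^\circ$. So the scheme of pairs $C\subset V$, with
$C\in W^\circ$ and $V$ of degree $n$, is a projective bundle over
$W^\circ$. Let $\mathcal V\to B$ be the family of all smooth
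hypersurfaces of degree $n$. The pairs with $V$ smooth form a
non-empty integral open subscheme of $\Hilb^{sc}(\mathcal V/B)$. It
dominates $B$ by Corollary~\ref{cor:dominant}.
\end{proof}

\begin{ex}
The scheme $\Hilb\PP^4$ is nonsingular at every arithmetically
Gorenstein curve \cite{MR}, and $h^0(\mathcal I_{C/\PP^4}(n))$ is
locally constant near such a curve. So if a smooth arithmetically
Gorenstein curve lies on one smooth cubic or quartic $3$-fold, then an
arithmetically Gorenstein deformation of it lies on the general one.
Take for instance the curve of degree $14$ and genus $15$ defined by
the $6\times6$ Pfaffians of a general skew-symmetric $7\times7$ matrix
of linear forms. It is cut out by cubics, so it lies on a smooth
quartic. Hence a general quartic $3$-fold contains such a curve. This
particular case is known from the Pfaffian representations of a
general quartic \cite{IMar,Beauville}; in \cite{Beauville} their
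existence is checked by computer.
\end{ex}

\subsection{Necessity of the assumptions}\label{sharp}

\begin{ex}
Let $V$ be the Fermat quartic $\sum_{i=0}^4x_i^4=0$, and let $\ell$ be
a line $(u:\zeta u:av:bv:cv)$, where $\zeta^4=-1$ and $a^4+b^4+c^4=0$.
The partial derivatives of the equation span $\langle u^3,v^3\rangle$
on $\ell$, so $h^1(N_{\ell/V})=1$. As in the proof of
Corollary~\ref{cor:converse}, $\kappa_\ell\ne0$. So
Theorem~\ref{thm:main} does not hold for obstructed curves. It shows
here that $\Hilb V$ is singular at all these lines, which is a
classical fact.
\end{ex}

\begin{ex}\label{ex:weak}
Let $E$ be the $(-2)$-curve on the Hirzebruch surface $\mathbf F_2$.
Put $V=\PP^1\times\mathbf F_2$ and $C=\{\mathrm{pt}\}\times E$. Then
$-K_V$ is big and base point free. We have
$N\simeq\cO_{\PP^1}\oplus\cO_{\PP^1}(-2)$, and $C$ moves in a family
parametrized by $\PP^1$, so $C$ is unobstructed. But $\kappa_C\ne0$,
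since $E$ does not extend to the nontrivial first order deformation of
$\mathbf F_2$.
\end{ex}

\subsection{Singularities over $\mathbb Z$ and higher order}
\label{murphy}

Vakil \cite{Vakil} proved that every singularity of finite type over
$\mathbb Z$ occurs, up to smooth morphisms, on the Hilbert scheme of
smooth curves in some projective space, and he asked about curves in
$\PP^3$. Being reduced and being killed by $p$ are both invariants of
a singularity type. So Theorem~\ref{thm:space}~(2) shows that for no
prime $p$ does the type of $\Spec\mathbb F_p$ occur on
$\Hilb^{sc}\PP^3_{\mathbb Z}$. This restriction cannot be removed by
inverting finitely many primes.

Our results concern the first order only. They leave open the
possibility that a relative Hilbert scheme is locally smooth over a
non-reduced subscheme of the base, such as $\Spec k[t]/(t^2)$ or
$\Spec\mathbb Z/p^2$. We do not know whether this happens, that is,
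whether an unobstructed curve on a Fano $3$-fold $V$ can fail to
deform with $V$ at some higher order.

\begin{thebibliography}{99}

\bibitem{AZ}
P.~Achinger and M.~Zdanowicz: Serre--Tate theory for Calabi--Yau
varieties, arXiv:1807.11295.

\bibitem{Beauville}
A.~Beauville: Determinantal hypersurfaces (with an appendix by
F.-O.~Schreyer), {\em Michigan Math. J.} {\bf 48} (2000), 39--64.

\bibitem{BK}
M.~Brion and S.~Kumar: {\em Frobenius splitting methods in geometry
and representation theory}, Birkh\"auser, 2005.

\bibitem{Clemens}
H.~Clemens: Cohomology and obstructions II: Curves on $K$-trivial
threefolds, arXiv:math/0206219.

\bibitem{EH}
Ph.~Ellia and R.~Hartshorne: Smooth specializations of space curves:
questions and examples, in {\em Commutative algebra and algebraic
geometry (Ferrara)}, Dekker, 1999, 53--79.

\bibitem{IMan}
A.~Iliev and L.~Manivel: Prime Fano threefolds and integrable systems,
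arXiv:math/0606211.

\bibitem{IMar}
A.~Iliev and D.~Markushevich: Quartic $3$-fold: Pfaffians, vector
bundles, and half-canonical curves, {\em Michigan Math. J.} {\bf 47}
(2000), 385--394.

\bibitem{Kleiman}
S.~L.~Kleiman: Geometry on Grassmannians and applications to splitting
bundles and smoothing cycles, {\em Publ. Math. IH\'ES} {\bf 36}
(1969), 281--297.

\bibitem{Kodaira}
K.~Kodaira: On stability of compact submanifolds of complex manifolds,
{\em Amer. J. Math.} {\bf 85} (1963), 79--94.

\bibitem{MR}
R.~M.~Mir\'o-Roig: Nonobstructedness of Gorenstein subschemes of
codimension $3$ in $\PP^n$, {\em Beitr\"age Algebra Geom.} {\bf 33}
(1992), 131--138.

\bibitem{MN}
S.~Mukai and H.~Nasu: Obstructions to deforming curves on a $3$-fold,
I: A generalization of Mumford's example and an application to Hom
schemes, arXiv:math/0609284.

\bibitem{Mumford}
D.~Mumford: Further pathologies in algebraic geometry, {\em Amer. J.
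Math.} {\bf 84} (1962), 642--648.

\bibitem{N1}
H.~Nasu: Obstructions to deforming curves on a $3$-fold, II:
Deformations of degenerate curves on a del Pezzo $3$-fold,
arXiv:math/0609286.

\bibitem{N2}
H.~Nasu: Obstructions to deforming curves on a prime Fano $3$-fold,
arXiv:1804.08362.

\bibitem{Vakil}
R.~Vakil: Murphy's law in algebraic geometry: badly-behaved
deformation spaces, {\em Invent. Math.} {\bf 164} (2006), 569--590.

\bibitem{Z}
M.~Zdanowicz: Liftability of singularities and their Frobenius
morphism modulo $p^2$, arXiv:1603.05104.

\end{thebibliography}

\end{document}
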